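\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,cite}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ME}{\mathcal{ME}}
\newcommand{\MG}{\mathcal{MG}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
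\newcommand{\qtq}[1]{\quad\text{#1}\quad}

\begin{document}

\title[2d focusing NLS]{Soliton resolution slightly above the ground state for the 2$d$ nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution for the mass-supercritical focusing nonlinear Schr\"odinger equation in the plane, at energies up to slightly more than that of the ground state: a global $H^1$ solution splits into a free wave and at most one soliton. For nonlinearities up to the quintic one, no other hypothesis is needed. For higher powers we assume radial symmetry or a given bound on the kinetic energy. The proof rests on a spectral gap for the linearized operator and on dispersive estimates in the frame of an accelerating soliton.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the long-time behavior of solutions to the planar focusing nonlinear Schr\"odinger equation
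\begin{equation}\label{nls}
\begin{cases}(i\partial_t+\Delta)u=-|u|^pu,\\ u(0)=u_0\in H^1(\R^2),\end{cases}
\end{equation}
with $2<p<\infty$. Let $Q$ be the \emph{ground state}, that is, the positive radial $H^1$ solution of $-\Delta Q+Q=Q^{p+1}$, and put $Q_\omega(x)=\omega^{1/p}Q(\sqrt\omega x)$. The functions $e^{i\omega t}Q_\omega$ and their Galilean boosts are solitons of \eqref{nls}.

The flow preserves the \emph{mass} and \emph{energy}
\[
M(u)=\int|u|^2\,dx,\qquad E(u)=\int\tfrac12|\nabla u|^2-\tfrac1{p+2}|u|^{p+2}\,dx.
\]
We compare a solution with $Q$ through the ratios
\[
\ME(u)=\frac{M(u)^{\frac2{p-2}}E(u)}{M(Q)^{\frac2{p-2}}E(Q)},\qquad
\MG(u)=\frac{M(u)^{\frac2{p-2}}\|\nabla u\|_{L^2}^2}{M(Q)^{\frac2{p-2}}\|\nabla Q\|_{L^2}^2},
\]
which are unchanged by the scaling $u\mapsto\lambda^{2/p}u(\lambda^2t,\lambda x)$.

Arora, Dodson, and Murphy \cite{ADM} gave a short proof that radial solutions with $\ME(u_0)<1$ and $\MG(u_0)<1$ scatter. We describe what happens once the threshold $\ME=1$ has been crossed.

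\begin{theorem}\label{T1}
For each $2<p<\infty$ there exists $\eps>0$ with the following property. Let $u_0\in H^1(\R^2)$ satisfy
\begin{equation}\label{level}
\ME(u_0)<1+\eps,
\end{equation}
and if $p>4$ let $u_0$ be radial. Then the solution $u$ to \eqref{nls} does one of the following.
\begin{itemize}
\item[(i)] It blows up in finite positive time.
\item[(ii)] It scatters: $\|u(t)-e^{it\Delta}u_+\|_{H^1}\to0$ as $t\to\infty$ for some $u_+\in H^1$.
\item[(iii)] It scatters to a soliton: there exist $u_+\in H^1$, $\omega_+>0$, $\xi_+\in\R^2$, and functions $\gamma(t)$, $y(t)$ with $y(t)/t\to2\xi_+$ such that
\[
\lim_{t\to\infty}\bigl\|u(t)-e^{i\gamma(t)+i\xi_+\cdot(x-y(t))}Q_{\omega_+}(x-y(t))-e^{it\Delta}u_+\bigr\|_{H^1}=0.
\]
\end{itemize}
\end{theorem}

Given a bound on the kinetic energy, we can dispense with symmetry for every power.

\begin{theorem}\label{T2}
For each $2<p<\infty$ and $A<\infty$ there exists $\eps>0$ such that every forward-global solution to \eqref{nls} obeying \eqref{level} and $\limsup_{t\to\infty}\MG(u(t))\le A$ satisfies \textup{(ii)} or \textup{(iii)}.
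\end{theorem}

\begin{remark}
The same statements hold for negative times. In case (iii),
\[
M(u)=M(Q_{\omega_+})+\|u_+\|_{L^2}^2,\qquad E(u)=E(Q_{\omega_+})+\tfrac12|\xi_+|^2M(Q_{\omega_+})+\tfrac12\|\nabla u_+\|_{L^2}^2,
\]
so that $\ME(u)\ge1$. Under the hypotheses of \cite{ADM} one has $\MG(u(t))<1$ for all $t$, and only (ii) remains. For non-radial data with $p>4$, we do not prove that $\eps$ can be taken independent of $A$. The proofs give no explicit value of $\eps$.
\end{remark}

Scattering below the threshold is known without symmetry \cite{AN,FXC,Gue}, and Ma \cite{Ma} found the growth of the scattering norm as $\ME\uparrow1$. Solutions with $\ME=1$ were classified in \cite{CFR,GI}, following \cite{DR}. We use the results of \cite{AN,FXC,Gue,CFR,GI} below. Above the threshold, \cite{DR2} gives sufficient conditions for scattering or blowup of data with finite variance.

The closest earlier work is that of Nakanishi and Schlag \cite{NS}, who obtained the alternatives (i)--(iii) for the radial cubic equation in three dimensions. Asymptotic stability of moving solitons is also understood in three dimensions, given suitable spectral information \cite{Bec,Cuc}. The energy-space results in the plane \cite{CT,Miz} assume spectral hypotheses and treat solitons at rest. We use Kim's recent theorem \cite{Kim} on the absence of embedded eigenvalues, which leaves aside internal modes and threshold resonances; see \cite{CGNT} for numerical work on the former. To treat non-radial blowup for $p\le4$, we use the virial multiplier of Yang and Liu--Yang \cite{Yang,LY}.

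The proof is organized as follows. In Section~\ref{S:spectral} we rule out internal modes and threshold resonances for all $p>2$. Section~\ref{S:frame} contains the main estimates. The velocity of the soliton is known only to have bounded variation, and the planar dispersive kernel $1/t$ is not integrable. As a result, the acceleration produces an error of the same logarithmic size as the free resolvent. We show that it cannot cancel the free term; this comes down to the inequality $\pi/\sqrt3<\log9$. In Section~\ref{S:virial} we bound the kinetic energy of global solutions. In Section~\ref{S:scattering} we show that a bounded nonscattering solution eventually stays near the ground state, and then that it scatters to a soliton.

\section{Preliminaries}

Implicit constants, and constants called $c$ or $C$, may depend on $p$. We write $\langle\cdot,\cdot\rangle$ for $L^2$ pairings in space, time, or both. We use the norms
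\[
\|f\|_X=\|\langle x\rangle^{3/2}f\|_{L^2},\qquad\|f\|_{X^*}=\|\langle x\rangle^{-3/2}f\|_{L^2},\qquad\|v\|_S=\|v\|_{L_t^\infty L_x^2\cap L_t^3L_x^6}.
\]
Note that $X\subset L^1$ and that $X^*$ contains the constants. The Fourier transform in time is $\hat F(\tau)=\int e^{i\tau t}F(t)\,dt$, and a function of $\tau$ also denotes the associated multiplier. Finally, $\dist(f,\cS)$ is the $H^1$ distance from $f$ to $\cS=\{e^{i\gamma}Q(\cdot-y):\gamma\in\R,\ y\in\R^2\}$.

\subsection{Linear estimates; local theory}
The Strichartz estimates and the embedding $V^{5/2}\subset U^3$ (see \cite[Section 2]{HHK}) give, for continuous $\Gamma:[0,T]\to L^2$,
\begin{equation}\label{variation}
\|e^{it\Delta}\Gamma(t)\|_S\lesssim\|\Gamma\|_V:=\|\Gamma(0)\|_{L^2}+\sup_{t_0<t_1<\cdots}\Bigl(\sum_n\|\Gamma(t_{n+1})-\Gamma(t_n)\|_{L^2}^{5/2}\Bigr)^{2/5}.
\end{equation}

For real $\tau\ne0$, the resolvent $R(\tau)=(-\Delta-\tau-i0)^{-1}:X\to X^*$ is compact and norm continuous, and it tends to zero as $|\tau|\to\infty$. As $\tau\to0$,
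\begin{equation}\label{resolvent}
R(\tau)F=\bigl(c_*-\tfrac1{4\pi}\log(-\tau-i0)\bigr)\int F\,dx+G_0F+o(\|F\|_X),
\end{equation}
where $c_*$ is a constant and $G_0F=-\frac1{2\pi}\log|x|*F$; see \cite{Agmon,JN}.

For the $H^1$ local theory we refer to \cite{Caz}. In particular, solutions are unique in $L_t^\infty H^1$. A solution that is bounded in $H^1$ on $[0,\infty)$ scatters if and only if it lies in $L_{t,x}^{2p}([0,\infty)\times\R^2)$.

\subsection{Variational analysis}
The function $Q$ is smooth, $Q'(r)<0$ for $r>0$, $Q(0)>1$, and $Q$ decays exponentially together with its derivatives. Set
\[
L_-=-\Delta+1-Q^p,\qquad L_+=-\Delta+1-(p+1)Q^p.
\]
Then $\ker L_-$ is spanned by $Q$, and $\ker L_+$ by $\partial_1Q,\partial_2Q$. The form of $L_-$ is coercive on the $H^1$-orthogonal complement of $Q$, and that of $L_+$ on the $H^1$-orthogonal complement of $Q,\partial_1Q,\partial_2Q$; see \cite{Kwong,Weinstein,CGNT}.

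By scaling, we will be able to assume
\begin{equation}\label{normal}
M(u)=M(Q),\qquad E(u)\le(1+\eps)E(Q),\qquad0<\eps\le1.
\end{equation}
Write $d(u)=\|\nabla u\|_{L^2}^2-\|\nabla Q\|_{L^2}^2$. Since $pE(Q)=\frac{p-2}2\|\nabla Q\|_{L^2}^2$, \eqref{normal} implies
\begin{equation}\label{K}
K(u):=\|\nabla u\|_{L^2}^2-\tfrac p{p+2}\|u\|_{L^{p+2}}^{p+2}=pE(u)-\tfrac{p-2}2\|\nabla u\|_{L^2}^2\le C\eps-\tfrac{p-2}2d(u).
\end{equation}

\begin{lemma}[Distance to the ground state]\label{L:dist}
If $u\in H^1$ obeys \eqref{normal} and $d=d(u)\ge0$, then
\[
\|\Im(\bar u\nabla u)\|_{L^1}\lesssim\dist(u,\cS)\lesssim\min\{d,\sqrt d\}+\sqrt\eps.
\]
\end{lemma}

\begin{proof}
The first bound holds because $\Im(\bar f\nabla f)=0$ for $f\in\cS$. The second is trivial unless $d+\eps$ is small. In that case $u$ nearly optimizes the Gagliardo--Nirenberg inequality, and so is close to $\cS$ by the compactness of optimizing sequences. We may suppose that the nearest point is $Q$. Then $v=u-Q$ is orthogonal to $iQ$ and $\nabla Q$ in the real inner product of $H^1$, and $2\Re(v,Q)_{H^1}=d-\|v\|_{H^1}^2$. Expanding $E+\frac12M$ about $Q$ gives $\eps\ge c\|v\|_{H^1}^2-Cd^2$.
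\end{proof}

\subsection{Solutions at or below the threshold}
We need the following known facts.

\begin{theorem}[\cite{AN,FXC,Gue,CFR,GI}]\label{known}
If $\ME(u_0)<1$ and $\MG(u_0)<1$, then $u$ is global and scatters in both time directions. Suppose next that $u$ is defined and bounded in $H^1$ on all of $\R$. If $\ME(u)<1$, then $\MG(u_0)<1$ and $E(u)\ge0$. If $M(u)=M(Q)$ and $E(u)=E(Q)$, then $u_0\in\cS$ or $u$ scatters in at least one direction.
\end{theorem}

\begin{lemma}[Profiles and stability, \cite{AN,FXC,Gue}]\label{L:profile}
A bounded sequence in $H^1$ has a subsequence of the form
\[
\phi_n=\sum_{j\le J}e^{is_n^j\Delta}\psi^j(\cdot-x_n^j)+w_n^J,\qquad\lim_{J\to\infty}\limsup_{n\to\infty}\|e^{it\Delta}w_n^J\|_{L_{t,x}^{2p}\cap L_t^\infty L_x^{p+2}}=0.
\]
Here $s_n^j\equiv0$ or $s_n^j\to\pm\infty$, $\psi^j$ is the weak limit of $e^{-is_n^j\Delta}\phi_n(\cdot+x_n^j)$, and mass and energy decouple as $n\to\infty$.

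Let $u_n$ be the solution with data $\phi_n$, and $U^j$ the solution with $\|U^j(s_n^j)-e^{is_n^j\Delta}\psi^j\|_{H^1}\to0$. If every $U^j$ is global and scatters in both directions, then $\limsup_n\|u_n\|_{L_{t,x}^{2p}(\R\times\R^2)}<\infty$. The same bound holds on a half-line if $\phi_n$ converges in $H^1$ to the data of a solution that scatters on that half-line.
\end{lemma}

\section{Spectral analysis}\label{S:spectral}

The linearization of \eqref{nls} about $e^{it}Q$ leads to the system
\begin{equation}\label{eigen}
L_+f=\lambda g,\qquad L_-g=\lambda f.
\end{equation}
Kim \cite[Theorem 1.1]{Kim} proved that \eqref{eigen} has no nonzero $H^2$ solution when $\lambda>1$. We treat the remaining range. Let $\cD$ be the space of smooth, bounded, real functions on $\R^2$ with gradient in $L^2$.

\begin{proposition}\label{P:gap}
Let $0<\lambda\le1$. If $f,g\in\cD$ solve \eqref{eigen} and $f^2+g^2-2\lambda fg\in L^1$, then $f=g=0$.
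\end{proposition}

In this section a dot denotes differentiation in $s=\log r$. The positive functions $z=-\dot Q/Q$ and $w=r^2Q^p$ satisfy
\begin{equation}\label{ode}
\dot z=z^2+w-r^2,\qquad\dot w=(2-pz)w.
\end{equation}
Set $\kappa=\frac4{p+4}$ and $Y=\frac p{p+2}w$. Let $\beta(z)=2z-z^2$ for $z\le1$ and $\beta(z)=1$ for $z\ge1$.

\begin{lemma}[Ground state bounds]\label{L:Q}
We have
\[
\dot z>\kappa z+Y\ge\tfrac2{2-\kappa}Y\qtq{and}Y\le\tfrac{2-\kappa}p\beta(\tfrac{pz}2).
\]
\end{lemma}

\begin{proof}
We use a Pohozaev function in the spirit of \cite{SW}. Let
\[
P=\dot z-\kappa z-Y=z^2-\kappa z-r^2+\tfrac2{p+2}w.
\]
The function $r^{-\kappa}Q^2P$ tends to zero as $s\to\pm\infty$, and \eqref{ode} gives
\[
\partial_s(r^{-\kappa}Q^2P)=\kappa^2r^{-\kappa}Q^2\bigl(z-\tfrac{p(p+4)}8r^2\bigr).
\]
If $P\le0$ somewhere, this function attains a nonpositive minimum. At that point $z=\frac{p(p+4)}8r^2$ and $\dot z\ge2z$, that is, $w\ge2z-z^2+r^2$. These relations imply $P\ge\frac p{p+2}z^2>0$, a contradiction. Thus $P>0$.

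Since $\dot z/z\to2$ as $s\to-\infty$, the ratio $\rho=Y/z$ has $\limsup_{s\to-\infty}\rho\le2-\kappa$. Also $\dot\rho=\rho(2-pz-\dot z/z)<\rho(2-\kappa-\rho)$. Hence $\rho\le2-\kappa$ everywhere, which completes the first claim. It follows that $dY/dz\le\frac{2-\kappa}2(2-pz)_+$, and integration from $z=0$ gives the second.
\end{proof}

In particular, $z$ increases from $0$ to $\infty$. Let $r_0$ be the radius at which $pz=2$, and define
\[
B_-(f)=\int|\nabla f|^2-Q^pf^2\,dx,\qquad B_+(f)=\int|\nabla f|^2-(p+1)Q^pf^2\,dx.
\]
We fix radial cutoffs $\chi_n\uparrow1$ in $C_c^\infty(\R^2)$ with $\|\nabla\chi_n\|_{L^2}\to0$.

\begin{lemma}[Coercivity]\label{L:coercive}
Let $0\ne f\in\cD$ and $\int fQ=0$. Then $B_-(f)>0$. If in addition $\int fQ^{p+1}=0$ and $\int_{|x|=r_0}xf=0$, then $B_+(f)>0$.
\end{lemma}

\begin{proof}
The forms and the constraints decouple over the radial part, the first angular harmonics, and the higher harmonics.

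\emph{Radial part.} We use a weighted Poincar\'e inequality (cf.\ \cite{CW}). Let $m,\Theta>0$, with $\Theta\to0$ as $s\to\pm\infty$, and suppose that $h=-\dot\Theta/m$ has $\dot h>0$. Then
\begin{equation}\label{poincare}
\inf_{c\in\R}\int(\sigma-c)^2m\,ds\le\int(\Theta/\dot h)\,\dot\sigma^2\,ds.
\end{equation}
Indeed, if $h(s_0)=0$, then $(\sigma(s)-\sigma(s_0))^2\le h(s)\int_{s_0}^s\dot\sigma^2/\dot h$, and we integrate this against $m$.

First take $m_1=r^2Q^2$ and $\Theta=-\dot Q$. Then $h=Q^{-1}-Q^{p-1}$, and $\Theta/\dot h=\tau_1Q^2$ with
\[
\tau_1=\frac1{1+(p-1)Q^p}<1.
\]
Next take $m_2=pwQ^2$ and $\Theta=wQ^2\exp\int_{-\infty}^s\eta(z)$, where $\eta=z^2/4$ for $z\le2$ and $\eta=z-1$ for $z\ge2$. As $\eta\le z$, we have $\Theta\lesssim wQ\to0$ at both ends. Now $\Theta/\dot h=\tau_2Q^2$ with
\[
\tau_2=\frac{pw}H,\qquad H=(p+2-\eta')\dot z+\eta\bigl((p+2)z-2-\eta\bigr).
\]
We claim that $H>pw+2r^2$. Since $2>\frac p{p-1}$, this implies $\dot h>0$ and $\tau_1+\tau_2<1$.

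To prove the claim, put $k=\dot z-Y>\kappa z$, so that $r^2=z^2-k+\frac2pY$. Lemma~\ref{L:Q} and the concavity of $\beta$ give $Y\le(1-\frac\kappa2)\beta(z)$. Since $\kappa\le\frac23$, $\frac{2-\kappa}p\le\frac23$, and $\beta(z)\le2z$, we get $\frac2pY\le\frac23\beta(z)$ and $\kappa z+Y\le\frac23(z+\beta(z))$. Therefore
\begin{align*}
H-pw-2r^2&=(p+4-\eta')k-2z^2-(\tfrac4p+\eta')Y+\eta\bigl((p+2)z-2-\eta\bigr)\\
&\ge4z-2z^2-\tfrac43\beta(z)-\tfrac23\eta'\,(z+\beta(z))+\eta(4z-2-\eta)\\
&=\begin{cases}\frac43z(1-z)^2+\frac12z^2-\frac1{16}z^4,&0<z\le1,\\
z-\frac12+\frac16(z-1)^2+(z-1)^3-\frac1{16}z^4,&1\le z\le2,\\
z^2-\frac23z-1,&z\ge2.\end{cases}
\end{align*}
Each expression is positive on its range; for the second, use $z^4/16<z/2$ when $z<2$.

If $f=Q\sigma$ is radial and compactly supported, then
\[
B_-(f)=2\pi\int Q^2\dot\sigma^2-m_1\sigma^2\,ds,\qquad B_+(f)=B_-(f)-2\pi\int m_2\sigma^2\,ds.
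\]
The two orthogonality conditions say that $\sigma$ has mean zero with respect to $m_1$ and $m_2$. For a general radial $f$, we apply \eqref{poincare} to $\chi_n\sigma$ and use Fatou's lemma. Under the respective hypotheses, this gives
\[
B_-(f)\ge2\pi\int(1-\tau_1)Q^2\dot\sigma^2\,ds,\qquad B_+(f)\ge2\pi\int(1-\tau_1-\tau_2)Q^2\dot\sigma^2\,ds.
\]
The right sides vanish only if $\sigma$ is constant, and then $f=0$.

\emph{Higher harmonics.} Put $Z=pz$ and $U=\frac{2p}{2-\kappa}Y=\frac{p^2(p+4)}{(p+2)^2}w$. Then
\[
\dot Z>U,\qquad\dot U=(2-Z)U,\qquad U\le2\beta(Z/2),\qquad(p+1)w<2U.
\]
The last inequality is equivalent to $(p-2)(p^2+5p+2)>0$. Thus $(p+1)Q^p<4/r^2$, and both forms are positive definite on harmonics of order at least two.

\emph{First harmonics.} The radial profile $f$ belongs to $H^1(ds)$. Since $w<U$ and $(p+1)w<2U$, it suffices to show that $\int\dot f^2+f^2\,ds$ is at least $\int Uf^2\,ds$ in general, and at least $2\int Uf^2\,ds$ when $f(r_0)=0$. Expanding $\int(\dot f-\phi f)^2\ge0$ gives
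\[
\int\dot f^2+f^2\,ds\ge\int(1-\dot\phi-\phi^2)f^2\,ds.
\]
The relations above show that $1-\dot\phi-\phi^2\ge U$ for $\phi=\phi_1:=U/Z-1$, which proves the first bound. The same inequality holds on $\{Z<2\}$ for $\phi_2=1-Z/2$. Moreover $\phi_0=U/(Z-2)$ obeys $-\dot\phi_0-\phi_0^2\ge U$. When $f(r_0)=0$, we may take $\phi=\phi_0+\phi_2$ on $\{Z<2\}$ and $\phi=\phi_0+\phi_1$ on $\{Z>2\}$. In each region the two summands have opposite signs, so $1-\dot\phi-\phi^2\ge2U$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:gap}]
Consider the quadratic form
\[
B(F,G)=B_+(F)+B_-(G)+\int F^2+G^2-2\lambda FG\,dx\ge B_+(F)+B_-(G).
\]
Testing \eqref{eigen} against $\chi_n(f,g)$ gives $B(f,g)=0$, and $(f,g)$ is $B$-orthogonal to all Schwartz pairs. The function $\tilde Q=Q+x\cdot\nabla Q$ satisfies $\int Q\tilde Q=0$ and $\langle L_+\tilde Q,\tilde Q\rangle=-\frac{p(p-2)}{p+2}\int Q^{p+2}<0$. Hence $B\le0$ on the span of
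\[
(f,g),\quad(\tilde Q,0),\quad(\partial_1Q,0),\quad(\partial_2Q,0),\quad(0,Q).
\]
All five first components are orthogonal to $Q$, because $\lambda f=L_-g$. Some nontrivial combination $(F,G)$ satisfies the four scalar conditions $\int GQ=\int FQ^{p+1}=0$ and $\int_{|x|=r_0}xF=0$. By Lemma~\ref{L:coercive}, it vanishes. The last four pairs are independent, so $g$ is a multiple of $Q$. Now \eqref{eigen} gives $f=0$, and then $g=0$.
\end{proof}

\section{Estimates in an accelerating frame}\label{S:frame}

Throughout this section, $\delta>0$ is small, $\xi:\R\to\R^2$ is absolutely continuous with $\int|\dot\xi|\,dt<\delta$, and $\dot y=2\xi$. Constants do not depend on $\delta$, $\xi$, or the time interval, and $o(1)$ tends to zero with $\delta$. Define
\[
\cG(t)f(x)=e^{i\int_0^t|\xi|^2+i\xi(t)\cdot(x-y(t))}f(x-y(t)).
\]
Then $(i\partial_t+\Delta)\cG=\cG(i\partial_t+\Delta-\dot\xi\cdot x)$ and $\nabla\cG=\cG(\nabla+i\xi)$. The equations below are understood in Duhamel form, with the propagator $\cU(t,s)=\cG(t)^{-1}e^{i(t-s)\Delta}\cG(s)$.

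We will prove two estimates for $v\in C([0,T];L^2)$.

\begin{proposition}[Strichartz estimate]\label{P:Str}
If $(i\partial_t+\Delta-\dot\xi\cdot x)v=F+G$ on $[0,T]$, then
\[
\|v\|_S+\|e^{-it\Delta}\cG v\|_V\lesssim\|v(0)\|_{L^2}+\|v\|_{L_t^2X^*}+\|F\|_{L_t^2X}+\|G\|_{L_t^1L_x^2}.
\]
\end{proposition}

Let $\cV v=V_1v+V_2\bar v$, where $V_1=(1+\frac p2)Q^p$ and $V_2=\frac p2Q^p$. Let
\[
\Lambda v=\Bigl(\Im\int v\,\partial_\omega Q_\omega|_{\omega=1}\,dx,\ \Re\int v\,xQ\,dx\Bigr).
\]

\begin{proposition}[Local decay]\label{P:local}
Let $\vartheta$ be real with $|\dot\vartheta-1|\le\delta$. If
\begin{equation}\label{linear}
(i\partial_t+\Delta-\dot\vartheta-\dot\xi\cdot x)v+\cV v=F+G
\end{equation}
on $[0,T]$, then
\[
\|v\|_{L_t^2X^*}\lesssim\|v\|_{L_t^\infty L_x^2}+\|F\|_{L_t^2X}+\|G\|_{L_t^1L_x^2}+\|\Lambda v\|_{L_t^2}.
\]
\end{proposition}

\subsection{Reduction to a scalar operator}
For $s<t$, let $\bar\xi$ be the mean of $\xi$ over $[s,t]$, and set $\Phi(t,s)=\int_s^t|\xi-\bar\xi|^2$. A direct computation shows that $\cU(t,s)$ has the kernel
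\begin{equation}\label{kernel}
\frac{e^{-i\Phi(t,s)}}{4\pi i(t-s)}\exp i\Bigl[\frac{|x-x'|^2}{4(t-s)}+(\bar\xi-\xi(t))\cdot x-(\bar\xi-\xi(s))\cdot x'\Bigr],
\end{equation}
and that
\begin{equation}\label{dPhi}
\partial_t\Phi=|\xi(t)-\bar\xi|^2,\quad\partial_s\Phi=-|\xi(s)-\bar\xi|^2,\quad\partial_t\partial_s\Phi=\frac{2(\xi(t)-\bar\xi)\cdot(\xi(s)-\bar\xi)}{t-s}.
\end{equation}

Choose a positive function that dominates $|\dot\xi|$ and has integral $\delta$. For $j\ge0$, let $\cP_j$ be the partition of $\R$ into $3^j$ intervals over each of which this function has integral $\delta3^{-j}$. These partitions are nested. Let $j(t,s)\ge1$ be the first index $j$ for which $\cP_j$ separates $s$ from $t$. Then $\xi$ varies by at most $3\delta3^{-j(t,s)}$ on $[s,t]$.

It follows that \eqref{kernel} equals the kernel of $e^{i(t-s)\Delta}$, plus $\frac{e^{-i\Phi}-1}{4\pi i(t-s)}$, plus an error bounded by
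\[
C\langle x\rangle^{\frac13}\langle x'\rangle^{\frac13}\Bigl[\frac{(\delta3^{-j(t,s)})^{1/3}}{t-s}+\frac{\min\{1,\delta^2(t-s)\}}{(t-s)^{7/6}}\Bigr].
\]
The bracket is the kernel of an operator of norm $\cO(\delta^{1/3})$ on $L^2(\R)$. For the first term, apply Hilbert's inequality to each value of $j(t,s)$ and sum; for the second, use Young's inequality. Also $\langle x\rangle^{1/3}\in X^*$. Writing
\[
\cT F(t)=-i\int_{-\infty}^t\cU(t,s)F(s)\,ds,\qquad Dq(t)=\int_{-\infty}^t\frac{e^{-i\Phi(t,s)}-1}{t-s}q(s)\,ds,
\]
we conclude that for $F$ compactly supported in time and $q=\int F\,dx$,
\begin{equation}\label{expansion}
\bigl\|\cT F+RF+\tfrac1{4\pi}Dq\bigr\|_{L_t^2X^*}\lesssim\delta^{1/3}\|F\|_{L_t^2X}.
\end{equation}

We will estimate $D$ in the norm
\[
\|q\|_\cH=\|\ell^{1/2}q\|_{L^2(\R)},\qquad\ell(\tau)=1+\tfrac12\log(1+\tau^{-2}).
\]

\begin{lemma}\label{L:scalar}
For compactly supported $q\in L^2(\R)$ and disjoint intervals $J_1,\dots,J_N$,
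\begin{gather}
|\langle Dq,q\rangle|\lesssim\|q\|_\cH^2,\qquad\|q\|_\cH^2+\Re\langle Dq,q\rangle\ge c\|q\|_\cH^2-C\|q\|_{L^2}^2,\label{D1}\\
\|\ell^{-1}Dq\|_{L^2}\le o(1)\|q\|_\cH,\label{D2}\\
\sum_{n\le N}\|1_{J_n}q\|_\cH^2\lesssim\log(2N)\|q\|_\cH^2.\label{D3}
\end{gather}
\end{lemma}

\begin{proof}
For a function $k(t,s)$, write
\[
[k]=\iint_{s<t}\frac{k(t,s)}{t-s}\,q(s)\overline{q(t)}\,ds\,dt.
\]
Then $\langle Dq,q\rangle=[e^{-i\Phi}-1]$ and $\|q\|_\cH^2=\|q\|_{L^2}^2+\Re[1-e^{-(t-s)}]$.

To prove \eqref{D3}, complete the $J_n$ to a partition of $\R$ into at most $2N+1$ intervals. Bisect this family repeatedly and apply Hilbert's inequality at each stage. This shows that pairs $(t,s)$ from different intervals contribute $\cO(\log(2N)\|q\|_{L^2}^2)$ to $\|q\|_\cH^2$, and \eqref{D3} follows.

\emph{Step 1: the transition region.} Set
\[
\lambda_j=9^j/\delta,\qquad g(t,s)=(t-s)/\lambda_{j(t,s)},\qtq{so that}0\le\Phi\le9\delta g.
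\]
If one variable is fixed and the other moves away from it, then $j(t,s)$ does not increase. Thus $g$ increases, and $dg/g=d(t-s)/(t-s)$ between its jumps. Schur's test gives
\begin{equation}\label{schur}
|k|\le h(g)\quad\Longrightarrow\quad|[k]|\le\|q\|_{L^2}^2\int_0^\infty h(g)\,\frac{dg}g.
\end{equation}

\emph{Step 2: the positive part.} For an interval $I$, let $q_{I,\lambda}=(1+\lambda\partial_t)^{-1}1_Iq$. This is the convolution of $1_Iq$ with $\lambda^{-1}e^{-t/\lambda}1_{t>0}$, and $\|q_{I,\lambda}\|_{L^2}^2=\Re\langle q_{I,\lambda},1_Iq\rangle$. Hence
\begin{equation}\label{N}
\cN(q)^2:=\sum_{j\ge0}\sum_{I\in\cP_j}\int_{\lambda_j}^{\lambda_{j+1}}\|q_{I,\lambda}\|_{L^2}^2\frac{d\lambda}\lambda=\Re[e^{-g}-e^{-\delta(t-s)}].
\end{equation}
In the same way, $\cN_0(q)^2:=\Re[e^{-\delta(t-s)}-e^{-(t-s)}]\ge0$. For $I\in\cP_j$, abbreviate $q_I=q_{I,\lambda_{j+1}}$. By Plancherel, $\|q_{I,\lambda}\|_{L^2}$ decreases in $\lambda$, so
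\begin{equation}\label{log9}
\cN(q)^2\ge\log9\,\sum_j\sum_{I\in\cP_j}\|q_I\|_{L^2}^2.
\end{equation}

\emph{Step 3: the long-range part.} Let $0\le\varphi\le1$ be smooth, with $\varphi=0$ on $(-\infty,1]$ and $\varphi=1$ on $[2,\infty)$. We claim that for a large absolute constant $L$ and $\delta\le1/L$,
\begin{equation}\label{long}
\bigl|[e^{-i\Phi}\varphi(g/L)]\bigr|\le\tfrac9{10}\cN(q)^2\qtq{and}\bigl|[\varphi(g/L)]\bigr|\le\tfrac9{10}\cN(q)^2.
\end{equation}
We prove the first bound; the second follows by the same argument with $\Phi$ replaced by $0$.

The pairs with $j(t,s)=j$ are those with $s\in I_m$, $t\in I_n$, and $m<n$, where $I_1<I_2<I_3$ are the children of some $J\in\cP_{j-1}$. Extend $\xi|_J$ continuously by constants outside $J$, let $\Phi_J$ be the corresponding phase, and put
\[
b(t,s)=\frac{e^{-i\Phi_J(t,s)}}{t-s}\varphi\Bigl(\frac{t-s}{L\lambda_j}\Bigr),\qquad\tilde b=(1-\lambda_{j+1}\partial_t)(1-\lambda_{j+1}\partial_s)b.
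\]
After integration by parts, the contribution of $I_n\times I_m$ becomes
\[
\iint_{\R^2}\tilde b(t,s)\,q_{I_m}(s)\overline{q_{I_n}(t)}\,ds\,dt.
\]
The squared oscillation of $\xi$ on $J$ is at most $9\delta/\lambda_j$, so \eqref{dPhi} gives
\[
|\tilde b(t,s)|\le(1+CL^{-1})\,(t-s)^{-1}\,1_{t-s\ge L\lambda_j}.
\]
The function $q_I$ vanishes to the left of $I$ and is a multiple of $e^{-t/\lambda_{j+1}}$ to the right of $I$. Thus $\|q_I\|_{L^1(\R\setminus I)}\lesssim\lambda_j^{1/2}\|q_I\|_{L^2}$. The kernel $\tilde b$ and its transpose map $L^1$ to $L^2$ with norm $\cO((L\lambda_j)^{-1/2})$. The tails therefore contribute $\cO(L^{-1/2})\|q_{I_m}\|_{L^2}\|q_{I_n}\|_{L^2}$.

For the main term, set $f_n=1_{I_n}|q_{I_n}|$ and $f=\sum_ne^{in\pi/3}f_n$. Since $\sin\frac\pi3=\sin\frac{2\pi}3=\frac{\sqrt3}2$ and convolution with $\mathrm{p.v.}\,1/t$ has norm $\pi$ on $L^2$,
\[
\sqrt3\sum_{m<n}\iint\frac{f_m(s)f_n(t)}{t-s}\,ds\,dt=\Bigl|\mathrm{p.v.}\iint\frac{f(s)\overline{f(t)}}{t-s}\,ds\,dt\Bigr|\le\pi\sum_n\|q_{I_n}\|_{L^2}^2.
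\]
Summing over $J$ and $j$, we obtain
\[
\bigl|[e^{-i\Phi}\varphi(g/L)]\bigr|\le\bigl(\tfrac\pi{\sqrt3}+CL^{-1/2}\bigr)\sum_j\sum_{I\in\cP_j}\|q_I\|_{L^2}^2.
\]
As $\pi/(\sqrt3\log9)<0.83$, the claim follows from \eqref{log9}. We now fix $L$.

\emph{Step 4: conclusion.} By \eqref{schur} and \eqref{N},
\begin{align}
\|q\|_\cH^2&=\cN_0(q)^2+\cN(q)^2+\Re[\varphi(g/L)]+\cO(\|q\|_{L^2}^2),\label{id1}\\
\langle Dq,q\rangle&=[e^{-i\Phi}\varphi(g/L)]-[\varphi(g/L)]+\cO(\delta\|q\|_{L^2}^2).\label{id2}
\end{align}
From \eqref{long} and \eqref{id1} we get $\|q\|_\cH^2\sim\cN_0(q)^2+\cN(q)^2+\|q\|_{L^2}^2$. The first bound in \eqref{D1} then follows from \eqref{id2}. For the second, add \eqref{id1} to the real part of \eqref{id2}. The terms $[\varphi(g/L)]$ cancel, and \eqref{long} applies to the remaining one.

Polarizing \eqref{long} and \eqref{id2} gives $|\langle Dq,q'\rangle|\lesssim\|q\|_\cH(\cN(q')+\delta\|q'\|_{L^2})$, which extends by density to all $q'\in\cH$. To prove \eqref{D2}, it remains to show that $\cN(q')=o(1)$ when $\|\ell q'\|_{L^2}=1$. Write $q'=q_0+\dot f$, where $q_0$ is the part with $|\tau|\le\delta^{1/4}$ and $\|f\|_{H^1}\lesssim\delta^{-1/4}$. Then $\cN(q_0)\lesssim\|q_0\|_\cH=o(1)$. The identity $1_I\dot f=\partial_t(1_If)-f\partial_t1_I$ shows that
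\[
\|(1+\lambda\partial_t)^{-1}1_I\dot f\|_{L^2}\lesssim\lambda^{-1/2}\|f\|_{H^1}\qquad(\lambda\ge1).
\]
Hence $\cN(\dot f)^2\lesssim\sum_j3^j\lambda_j^{-1}\delta^{-1/2}\lesssim\delta^{1/2}$.
\end{proof}

\subsection{Proof of the estimates}
Define $\|F\|_\cX=\|F\|_{L_t^2X}+\|\int F\,dx\|_\cH$.

\begin{proof}[Proof of Proposition~\ref{P:Str}]
By \eqref{resolvent}, $R(\tau)F=\frac{\ell(\tau)}{4\pi}\int F\,dx+\cO(\|F\|_X)$ uniformly in $\tau$. So for $F$ compactly supported in time and $q=\int F\,dx$, \eqref{expansion} yields
\begin{equation}\label{TFF}
\langle\cT F,F\rangle=-\tfrac1{4\pi}\bigl(\|q\|_\cH^2+\langle Dq,q\rangle\bigr)+\cO(\|F\|_{L_t^2X}^2).
\end{equation}
We also have $\|\int\cU(0,s)F(s)\,ds\|_{L^2}^2\le2|\langle\cT F,F\rangle|$. Thus \eqref{D1} and \eqref{D3} give, for disjoint intervals $J_n$,
\begin{equation}\label{increments}
\sum_{n\le N}\Bigl\|\int_{J_n}\cU(0,s)F(s)\,ds\Bigr\|_{L^2}^2\lesssim\log(2N)\|F\|_\cX^2.
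\end{equation}
The case $N=1$ implies
\begin{equation}\label{dual}
|\langle\cU(t,0)f,F\rangle|\lesssim\|f\|_{L^2}\|F\|_\cX,\qquad|\langle\cT G,F\rangle|\lesssim\|G\|_{L_t^1L_x^2}\|F\|_\cX.
\end{equation}

Now extend the given $F$ and $G$ by zero outside $[0,T]$, and pair $v=\cU(t,0)v(0)+\cT F+\cT G$ with $F$. Using \eqref{TFF}, \eqref{dual}, and the lower bound in \eqref{D1}, we find
\begin{equation}\label{charge}
\|F\|_\cX\lesssim\|v(0)\|_{L^2}+\|v\|_{L_t^2X^*}+\|F\|_{L_t^2X}+\|G\|_{L_t^1L_x^2}.
\end{equation}
By \eqref{increments}, the $N$th largest increment of $\int_0^t\cU(0,s)F(s)\,ds$ over any partition is at most $C(N^{-1}\log(2N))^{1/2}\|F\|_\cX$. This sequence is summable to the power $5/2$. The contribution of $G$ has total variation at most $\|G\|_{L_t^1L_x^2}$. This proves the bound on the $V$ norm, and \eqref{variation} gives the bound in $S$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:local}]
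We multiply $v$ by a smooth approximation of $1_{[0,T]}$, which adds at most $2\|v\|_{L_t^\infty L_x^2}$ to the norm of $G$. We may thus assume that \eqref{linear} holds on $\R$, with $v,F,G$ compactly supported in time. Let
\[
\mathcal E=o(1)\|v\|_{L_t^2X^*}+\|F\|_{L_t^2X}+\|G\|_{L_t^1L_x^2}.
\]
Fix a real $\chi\in C_c^\infty(\R^2)$ with $\int\chi=1$, and define
\[
\Pi(\tau)f=f-(1-\ell(\tau)^{-1})\langle f,\chi\rangle\qquad(f\in X^*).
\]
This operator multiplies constants by $\ell^{-1}$. By \eqref{resolvent}, the symbols $\Pi-1$ and $\Pi R$ extend continuously to $\R$, take compact values, and vanish at infinity. Moreover,
\begin{equation}\label{PiR}
(\Pi R)(0)F=\tfrac1{4\pi}\int F\,dx+\Pi(0)G_0F.
\end{equation}

Apply $\Pi$ to the identity $e^{i\vartheta}v=\cT e^{i\vartheta}(F-\cV v)+\cT e^{i\vartheta}G$. The adjoint $\Pi^*$ maps $L_t^2X$ boundedly into $\cX$, so the last term is controlled by \eqref{dual}. For the other term we use \eqref{expansion}, \eqref{D2}, and \eqref{charge}. The outcome is
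\[
\|\Pi e^{i\vartheta}v-\Pi Re^{i\vartheta}\cV v\|_{L_t^2X^*}\lesssim\mathcal E.
\]
Here we may replace $\vartheta(t)$ by $t$ (compare \cite{Bec}). Indeed, the commutator of $e^{i(\vartheta(t)-t)}$ with a $C_c^\infty$ multiplier has a kernel of size $\cO(\delta\langle t-s\rangle^{-2})$, and both $\Pi-1$ and $\Pi R$ are uniform limits of such multipliers.

Put $a=\hat v(\lambda)$, $b=\overline{\hat v(-\lambda)}$, $F_a=V_1a+V_2b$, and $F_b=V_2a+V_1b$. By Plancherel, the pair
\[
\mathbf M(\lambda)(a,b):=\Bigl(\Pi(\lambda-1)a-(\Pi R)(\lambda-1)F_a,\ \Pi(-\lambda-1)b-\overline{(\Pi R)}(-\lambda-1)F_b\Bigr)
\]
has norm $\cO(\mathcal E)$ in $L_\lambda^2X^*$, where the bar conjugates the kernel. On $X^*\times X^*$, the operator $\mathbf M(\lambda)-1$ is compact, continuous in $\lambda\in\R$, and tends to zero at infinity.

We next find the kernel of $\mathbf M(\lambda)$. By symmetry, let $\lambda\ge0$. If $(a,b)$ lies in the kernel, then $b=R(-\lambda-1)F_b\in H^2$, since $\Pi(\tau)$ is invertible for $\tau\ne0$. There are three cases for $a$.
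\begin{itemize}
\item If $\lambda<1$, then $a=R(\lambda-1)F_a\in H^2$.
\item If $\lambda>1$, then $a=R(\lambda-1)F_a$. Both $\langle a,F_a\rangle+\langle b,F_b\rangle$ and $\langle b,F_b\rangle$ are real, so $\Im\langle R(\lambda-1)F_a,F_a\rangle=0$. Thus the spatial Fourier transform of $F_a$ vanishes on the circle of radius $\sqrt{\lambda-1}$. It is smooth, as $F_a$ decays exponentially, so again $a\in H^2$.
\item If $\lambda=1$, we pair the first equation with $\chi$ and use \eqref{PiR} to get $\int F_a=0$. Then $a-G_0F_a$ is constant, so $a\in L^\infty$ and $\nabla a\in L^2$.
\end{itemize}
In each case, $f=a+b$ and $g=a-b$ are smooth and solve \eqref{eigen}. If $\lambda>0$, they vanish by Kim's theorem or by Proposition~\ref{P:gap}, applied to real and imaginary parts. If $\lambda=0$, then $f\in\ker L_+$ and $g\in\ker L_-$. Since $\partial_\omega M(Q_\omega)\ne0$, they vanish provided that $\int f\,xQ=0$ and $\int g\,\partial_\omega Q_\omega|_{\omega=1}=0$.

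By compactness, we therefore have
\[
\|(a,b)\|_{X^*}\lesssim\|\mathbf M(\lambda)(a,b)\|_{X^*}+\Bigl|\int(a+b)xQ\Bigr|+\Bigl|\int(a-b)\partial_\omega Q_\omega|_{\omega=1}\Bigr|
\]
for all $a,b\in X^*$, uniformly in $\lambda\in\R$. Hence $\|v\|_{L_t^2X^*}\lesssim\mathcal E+\|\Lambda v\|_{L_t^2}$, and we absorb the $o(1)$ term.
\end{proof}

\section{Virial estimate}\label{S:virial}

The next result plays the role of the one-pass theorem of \cite{NS}.

\begin{proposition}\label{P:bounded}
Let $u$ be a forward-global solution obeying \eqref{normal} with $\eps=\eps(p)$ sufficiently small. Suppose that $p\le4$ or that $u$ is radial. Then $\MG(u(t))\le3$ for all large $t$.
\end{proposition}

Write $d(t)=d(u(t))$ and $\mathbf j=\Im(\bar u\nabla u)$. We first construct a suitable virial quantity.

\begin{lemma}\label{L:virial}
There exists $c_1=c_1(p)>0$ with the following property. For every $\eta>0$ there is $\Omega\ge1$ such that, if $\eps$ is small depending on $\eta$, each solution as in Proposition~\ref{P:bounded} admits a continuous function $J(t)$ with $|J|\le\Omega\|\mathbf j\|_{L^1}$ and
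\begin{equation}\label{virial}
J(t_2)-J(t_1)\le-c_1\int_{t_1}^{t_2}d(t)\,dt+\frac\eta\Omega(1+t_2-t_1)
\end{equation}
whenever $2\le t_1<t_2$ and $d\ge0$ on $[t_1,t_2]$.
\end{lemma}

\begin{proof}
\emph{Case 1: $p\le4$.} We quote the construction in \cite[Sections 2 and 4]{LY}, which applies to any nonzero $H^1$ solution. Fix $0<\theta<1<L$ and $k\in\{1,2\}$. With $z=x_k$, let
\[
m(t,z)=\int|u|^2\,dx_{3-k},\qquad m_\triangle(t,z)=\sup_{r>0,\,\pm}\frac2{r^2}\int_0^r(r-s)m(t,z\pm s)\,ds\ge m(t,z).
\]
There is a multiplier $G(t,z)$ with $0\le G\le e^LM(u)/\theta$ whose slope $h=\partial_zG$ satisfies
\[
0\le h\le1,\qquad h=1\text{ on }\{m_\triangle\ge\theta\},\qquad\int|\partial_zh|^2m\,dz\lesssim L^{-2}\|\nabla u\|_{L^2}^2.
\]
Furthermore, $J_k=\int G\,\mathbf j_k\,dx$ is locally absolutely continuous and $\int\partial_tG\,\mathbf j_k\,dx\le0$, so that
\[
\dot J_k\le\int h\bigl(2|\partial_ku|^2-\tfrac p{p+2}|u|^{p+2}\bigr)\,dx+\tfrac12\int\partial_zh\,\partial_zm\,dz.
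\]

We need errors that are very small near $\cS$. Let $W_k=\{x:m_\triangle(t,x_k)<\theta\}$. By Cauchy--Schwarz, the last integral is $\cO(L^{-1}\|\nabla u\|_{L^2}\|\nabla u\|_{L^2(W_k)})$. Since $p\le4$, the one-dimensional Gagliardo--Nirenberg inequality on each line $\{x_k=z\}$ gives $\int_{W_k}|u|^{p+2}\lesssim\theta^{p/2}\|u\|_{H^1(W_k)}^2$. Thus $J=J_1+J_2$ obeys
\[
\dot J\le2K(u)+C(L^{-1}+\theta)\|u\|_{H^1}\sum_k\|u\|_{H^1(W_k)}.
\]
We claim that for $d\ge0$,
\[
\|u\|_{H^1}\|u\|_{H^1(W_k)}\lesssim d+\sqrt\eps+e^{-c/\theta}.
\]
This follows from Lemma~\ref{L:dist} unless $\dist(u,\cS)$ is small. In that case, half of the mass lies in a ball of fixed radius about the center $y$ of the nearest element of $\cS$. Then $m_\triangle(t,z)\gtrsim\langle z-y_k\rangle^{-1}$, so $\langle x-y\rangle\gtrsim1/\theta$ on $W_k$. The claim now follows from the decay of $Q$ and Lemma~\ref{L:dist}.

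Fix $L$ large. For small $\theta$, \eqref{K} gives $\dot J\le-\frac{p-2}2d+C(\sqrt\eps+e^{-c/\theta})$, while $\Omega\sim_L1/\theta$. Choosing $\theta$ and then $\eps$ small proves \eqref{virial}.

\emph{Case 2: $u$ radial.} As in \cite{OT}, take a smooth radial $\phi$ that equals $|x|^2/2$ for $|x|\le2$, is constant for large $|x|$, and has $\nabla^2\phi\le\mathrm{Id}$. For $R\ge1$ and $\phi_R=R^2\phi(\cdot/R)$, set
\[
J=\int\nabla\phi_R\cdot\mathbf j\,dx=\frac12\frac d{dt}\int\phi_R|u|^2\,dx.
\]
The virial identity gives
\begin{equation}\label{radvirial}
\dot J\le2K(u)+CR^{-2}+C\int_{|x|>2R}|u|^{p+2}\,dx.
\end{equation}
Here $\Omega\sim R$. Since $p>2$, it suffices to prove, for large $R$, that
\begin{equation}\label{tail}
\int_{t_0}^{t_0+1}\int_{|x|>2R}|u|^{p+2}\,dx\,dt\lesssim R^{-p/2}\qquad(t_0\ge2).
\end{equation}

For $t_0\ge1$ and $0\le s\le1$, put $I_s=[t_0-s,t_0+1+s]$ and $\Sigma(s)=1+\int_{I_s}\|\nabla u\|_{L^2}^2\,dt$. Let $h>0$ with $s+2h\le1$, and write
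\[
\Sigma=\Sigma(s+2h),\qquad b=(\Sigma/h)^{1/2}R^{-1}+\Sigma R^{-2}.
\]
We first show that
\begin{equation}\label{exterior}
b^{\frac{p-2}2}\le cR\quad\Longrightarrow\quad\int_{I_{s+h}}\int_{|x|>2R}|u|^{p+2}\,dx\,dt\lesssim b^{p/2}.
\end{equation}
The function $U=\sqrt r\,u$ solves $iU_t+U_{rr}=-\frac1{4r^2}U-r^{-p/2}|U|^pU$. Choose $t_*$ in the left component of $I_{s+2h}\setminus I_{s+h}$ with $\|\nabla u(t_*)\|_{L^2}^2\le\Sigma/h$. Choose a Lebesgue point $r_*\in[R,2R]$ of $r\mapsto U_r(\cdot,r)\in L^2(I_{s+2h})$ with $\|U_r(\cdot,r_*)\|_{L_t^2}^2\lesssim\Sigma/R$.

The reflection $\tilde U(t,z)=U(t,r_*+|z|)$ solves the corresponding equation on the line, with the additional source $2U_r(t,r_*)\delta_{z=0}$. Let $N(t)=\|\tilde U\|_{L^{2p}([t_*,t];L^\infty)}$. We estimate it by Duhamel's formula and the one-dimensional dispersive bound, noting that convolution with $|t|^{-1/2}$ maps $L^2$ to $L^{2p}$ on bounded intervals. The free evolution is $\cO((\Sigma/h)^{1/4})$ in $L^\infty$. By conservation of mass, the potential and nonlinear terms are $\cO(1+R^{-p/2}\|\tilde U\|_{L^\infty}^{p-1})$ in $L_z^1$. Hence
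\[
N(t)\lesssim(Rb)^{1/2}+R^{-p/2}N(t)^{p-1}.
\]
Under the hypothesis of \eqref{exterior}, continuity gives $N\lesssim(Rb)^{1/2}$. The integral in \eqref{exterior} is $\cO(R^{-p/2}N^p)$, so \eqref{exterior} follows.

Now take $R=C_1h^{-1}\Sigma^{\frac{p-1}{2p}}$ with $C_1$ large. Then $b\le\Sigma^{1/p}$, and \eqref{exterior} applies. Multiply \eqref{radvirial} by a cutoff that equals one on $I_s$ and is supported in $I_{s+h}$, and integrate by parts twice in time. With \eqref{K}, this yields
\[
\Sigma(s)\le C(R^2/h+\Sigma^{1/2})\le Ch^{-3}\Sigma^{1-\frac1p}\le\tfrac12\Sigma(s+2h)+Ch^{-3p}.
\]
Iterating along $s_n=1-\rho^n$, where $\rho<1$ and $\rho^{3p}>\frac12$, we get $\Sigma(0)\lesssim1$ for all $t_0\ge1$. Hence $\Sigma(1)\lesssim1$ for $t_0\ge2$, and \eqref{exterior} with $s=0$, $h=\frac12$ gives \eqref{tail}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:bounded}]
Suppose that $\MG(u(t_*))>3$ for some $t_*\ge3$. By the local theory, $\MG(u(t))\ge2$ for $|t-t_*|\le\tau$, where $\tau=\tau(p)\in(0,1)$. For small $\eta$, \eqref{virial} then gives
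\[
J(t_*+\tau)-J(t_*-\tau)\le-4c_0,\qquad c_0=c_0(p)>0.
\]
Thus $J(t_*+\tau)\le-2c_0$ or $J(t_*-\tau)\ge2c_0$. Fix $\eta\ll c_0$, and take $\eps$ so small that also $\Omega\sqrt\eps\ll c_0$. Whenever $d\ge0$ and $|J|\ge c_0$, Lemma~\ref{L:dist} shows that
\begin{equation}\label{dlower}
d\gtrsim c_0/\Omega\qtq{and}d\gtrsim J^2/\Omega^2.
\end{equation}

Consider the first case, and let $t_1=t_*+\tau$. As long as $d\ge0$ and $J\le-c_0$ on $[t_1,t]$, \eqref{virial} and \eqref{dlower} imply
\[
-J(t)\ge I(t):=\tfrac32c_0+\tfrac{c_1}2\int_{t_1}^td(s)\,ds.
\]
Together with \eqref{dlower}, this improves both conditions, so they persist. Then $\dot I\gtrsim I^2/\Omega^2$, and $I$ becomes infinite within time $\cO(\Omega^2)$. This is impossible, as $u$ is forward global.

In the second case, the same argument runs backward from $t_*-\tau$ down to time $2$. It shows that $t_*\lesssim\Omega^2$.
\end{proof}

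\section{Scattering}\label{S:scattering}

We begin by showing that a bounded nonscattering solution is eventually trapped near $\cS$. This is a compactness argument of the kind used in \cite{DR,GI}.

\begin{lemma}[Trapping]\label{L:trap}
Given $A,\delta>0$, there exists $\eps>0$ such that the following holds. If $u$ obeys \eqref{normal}, has $\sup_{t\ge0}\|u(t)\|_{H^1}\le A$, and does not scatter forward in time, then $\dist(u(t),\cS)\le\delta$ for all large $t$.
\end{lemma}

\begin{proof}
Otherwise, there are such solutions $u_n$ with $\eps_n\to0$, and times $t_n\ge n$, for which $\phi_n=u_n(t_n)$ has $\dist(\phi_n,\cS)>\delta$ and
\begin{equation}\label{twosided}
\|u_n\|_{L_{t,x}^{2p}([0,t_n]\times\R^2)}\ge n,\qquad\|u_n\|_{L_{t,x}^{2p}([t_n,\infty)\times\R^2)}=\infty.
\end{equation}
Apply Lemma~\ref{L:profile} to $\phi_n$. If $s_n^j\equiv0$, then local compactness and uniqueness identify $U^j$ as the weak limit of $u_n(t_n+t,x_n^j+x)$. It is therefore global and bounded in $H^1$, and $E(U^j)\ge0$ by Theorem~\ref{known}. If $|s_n^j|\to\infty$, then $E(U^j)=\frac12\|\nabla\psi^j\|_{L^2}^2\ge0$, and $\MG(U^j(s_n^j))\to\frac{p-2}p\ME(U^j)$. The potential energy of the remainder vanishes in the limit. So decoupling gives $M(U^j)\le M(Q)$ and $E(U^j)\le E(Q)$ for each $j$.

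If $\ME(U^j)<1$ for every $j$, then all the $U^j$ scatter in both directions by Theorem~\ref{known}, contradicting \eqref{twosided}. Thus one profile, say $U^1$, has the mass and energy of $Q$. By decoupling, $w_n^1\to0$ in $L^2$, hence in $L^{p+2}$, and hence in $H^1$.

If $|s_n^1|\to\infty$, then $e^{it\Delta}\phi_n\to0$ in $L_{t,x}^{2p}$ on a half-line, and the small data theory contradicts \eqref{twosided}. Hence $\phi_n(\cdot+x_n^1)\to\psi^1$ in $H^1$. By \eqref{twosided} and stability, $U^1$ scatters in neither direction. Theorem~\ref{known} now gives $\psi^1\in\cS$, which contradicts $\dist(\phi_n,\cS)>\delta$.
\end{proof}

\begin{proposition}[Asymptotic stability]\label{P:AS}
There exists $\delta=\delta(p)>0$ such that every solution with $\sup_{t\ge0}\dist(u(t),\cS)\le\delta$ satisfies \textup{(iii)}.
\end{proposition}

\begin{proof}
We use the standard modulation decomposition (see \cite{Weinstein,Cuc}). Since $\partial_\omega M(Q_\omega)\ne0$, the implicit function theorem provides $C^1$ parameters with
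\[
u(t,x)=e^{i\gamma+i\xi\cdot(x-y)}(Q_\omega+w)(t,x-y),\qquad|\omega-1|+|\xi|+\|w\|_{H^1}\lesssim\delta,
\]
and
\begin{equation}\label{orth}
\Re w\perp Q_\omega,\ xQ_\omega,\qquad\Im w\perp\partial_\omega Q_\omega,\ \nabla Q_\omega.
\end{equation}
Put $\alpha=\dot\gamma-\xi\cdot\dot y+|\xi|^2$ and $\zeta(t)=\int_0^t(\dot y-2\xi)\,ds$. Let $\cV_\omega$ be defined like $\cV$, with $Q_\omega$ in place of $Q$. Then
\begin{multline*}
(i\partial_t+\Delta-\alpha-\dot\xi\cdot x-i\dot\zeta\cdot\nabla)w+\cV_\omega w\\
=(\alpha-\omega+\dot\xi\cdot x+i\dot\zeta\cdot\nabla-i\dot\omega\partial_\omega)Q_\omega-N-|w|^pw,
\end{multline*}
where $N=|Q_\omega+w|^p(Q_\omega+w)-Q_\omega^{p+1}-\cV_\omega w-|w|^pw$. As $p>2$,
\begin{equation}\label{Nbound}
|N|+|\nabla N|\lesssim e^{-|x|/2}(|w|+|w|^{p-1})(|w|+|\nabla w|),
\end{equation}
and the term $|\nabla w|$ is not needed in the bound for $|N|$.

When we differentiate \eqref{orth}, the linearized flow contributes nothing. This follows from \eqref{orth} and the identities $L_-Q_\omega=L_+\nabla Q_\omega=0$, $L_-(xQ_\omega)=-2\nabla Q_\omega$, and $L_+\partial_\omega Q_\omega=-Q_\omega$ for the linearization about $Q_\omega$. We obtain
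\begin{equation}\label{modulation}
\mathbf m:=|\dot\omega|+|\alpha-\omega|+|\dot\xi|+|\dot\zeta|\lesssim\|w\|_{X^*}^2+\||w|^{p+1}\|_{L^2}\lesssim\delta^2.
\end{equation}

To remove the transport term, set $v(t,x)=w(t,x-\zeta(t))$. Define $\vartheta$ by $\dot\vartheta=\alpha-\dot\xi\cdot\zeta$ and $\vartheta(0)=\gamma(0)$. Then $v$ solves \eqref{linear} with $G=-|v|^pv$. The source $F$ is the sum of $(\cV-\cV_\omega(\cdot-\zeta))v$ and the translates of $-N$ and of the modulation terms. If $\cG$ is built from $\xi$ and the path $y-\zeta$, then
\begin{equation}\label{decomposition}
u(t)=e^{i\gamma+i\xi\cdot(x-y)}Q_\omega(x-y)+\cG(t)e^{i\vartheta}v(t).
\end{equation}

With all norms taken over $[0,T]$, define
\[
\cZ(T)=\|v\|_{S\cap L_t^2X^*}+\|\nabla v\|_{S\cap L_t^2X^*}.
\]
This is continuous in $T$, and $\cZ(0)\lesssim\delta$. Assume that $\cZ=\cZ(T)\le\sqrt\delta$. Interpolation and Sobolev embedding show that $\cZ$ controls $v$ in $L_{t,x}^4$, $L_{t,x}^{4(p-1)}$, and $L_t^{3p/2}L_x^{3p}$, as well as $\nabla v$ in $L_{t,x}^4$. Therefore
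\[
\|G\|_{L_t^1H_x^1}\lesssim\|v\|_{L_t^{3p/2}L_x^{3p}}^p\|v\|_{L_t^3W_x^{1,6}}\lesssim\cZ^{p+1}.
\]
By \eqref{modulation}, $\|\mathbf m\|_{L_t^1}\lesssim\cZ^2\le\delta$ as long as $|\zeta|\le1$, and hence on all of $[0,T]$. In particular, $|\zeta|+|\dot\vartheta-1|\lesssim\delta$ and $\|\mathbf m\|_{L_t^2}\lesssim\delta$. Using \eqref{Nbound} and \eqref{orth}, we find
\[
\|F\|_{L_t^2X}+\|\nabla F\|_{L_t^2X}+\|G\|_{L_t^1H_x^1}+\|\Lambda v\|_{L_t^2}\lesssim\delta.
\]
After we extend $\xi$ by constants outside $[0,T]$, Section~\ref{S:frame} applies with $C\delta$ in place of $\delta$. Proposition~\ref{P:local} gives $\|v\|_{L_t^2X^*}\lesssim\delta$.

For the gradient, we use the Morawetz quantity $\Im\int\bar v\,\nabla a\cdot\nabla v\,dx$ with $a=\langle x\rangle$, which is $\cO(\delta^2)$. Its time derivative is
\[
\int2a_{jk}\Re(\partial_j\bar v\,\partial_kv)-\bigl(\tfrac12\Delta^2a+\dot\xi\cdot\nabla a\bigr)|v|^2\,dx+\cO\Bigl(\int|F+G-\cV v|(|v|+|\nabla v|)\,dx\Bigr).
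\]
Since $\nabla^2a\ge\langle x\rangle^{-3}\mathrm{Id}$ and $|\Delta^2a|\lesssim\langle x\rangle^{-3}$, integration gives
\[
\|\nabla v\|_{L_t^2X^*}^2\lesssim\delta^2+\delta\|\nabla v\|_{L_t^2X^*},\qtq{so}\|\nabla v\|_{L_t^2X^*}\lesssim\delta.
\]
Now apply Proposition~\ref{P:Str} to $e^{i\vartheta}v$ and to $(\nabla+i\xi)e^{i\vartheta}v$, counting $\cV v$ as part of the localized source. We obtain
\[
\cZ(T)+\|\Gamma\|_V+\|\nabla\Gamma\|_V\lesssim\delta,\qtq{where}\Gamma(t)=e^{-it\Delta}\cG(t)e^{i\vartheta}v(t).
\]
For small $\delta$ this improves the assumption $\cZ(T)\le\sqrt\delta$, so it holds for all $T$.

It follows that $\Gamma$ has finite $\frac52$-variation in $H^1$ on $[0,\infty)$, and so converges to some $u_+\in H^1$. Also $\mathbf m\in L^1(0,\infty)$, so $\omega$, $\xi$, and $\zeta$ have limits $\omega_+$, $\xi_+$, and $\zeta_+$. In particular, $y(t)/t\to2\xi_+$. Inserting these limits in \eqref{decomposition} gives (iii).
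\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
We may assume $u\ne0$. After a rescaling and a time translation, \eqref{normal} holds and $\sup_{t\ge0}\|u(t)\|_{H^1}\le C(p,A)$. Take $\delta$ from Proposition~\ref{P:AS} and $\eps$ from Lemma~\ref{L:trap}. If $u$ does not scatter, it eventually stays within $\delta$ of $\cS$, and so it satisfies (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
If (i) fails and $u\ne0$, we rescale so that \eqref{normal} holds. Proposition~\ref{P:bounded} gives $\limsup_{t\to\infty}\MG(u(t))\le3$, and we apply Theorem~\ref{T2} with $A=3$.
\end{proof}

\end{document}
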